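\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\calN}{\mathcal{N}}

\title{Learning Hidden Markov Models and Grammars with Few States}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A {\em Hidden Markov Model} (HMM) with $k$ states generates strings over an alphabet of size $m$. In the learning problem we see independent strings of length $T$ from an unknown model, and we must produce a model whose distribution is within $\epsilon$ of it in total variation.

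This problem arises throughout speech, language and biology. The known efficient algorithms need the model to be nondegenerate. Without such a condition, the algorithm of Abe and Warmuth (1992) takes time exponential in $m$ even when $k$ is constant. They also showed that for data from an arbitrary source, fitting a two-state probabilistic automaton is already intractable.

We show that when the data do come from a model with few states, no further condition is needed.
\begin{enumerate}
\item Every $k$-state HMM can be learned in time $m^{O(k)}(kT/\epsilon)^{O(k^3)}$, and the output is again a $k$-state HMM. The method extends to probabilistic automata and to partially observable Markov decision processes.
\item The factor $m^{O(k)}$ is optimal, up to the constant in the exponent, under the usual hardness hypothesis for noisy XOR.
\item For every fixed $k$, probabilistic context-free grammars with $k$ nonterminals can be learned in polynomial time from their sentences alone, whatever the size of the vocabulary.
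\end{enumerate}
As far as we know, these are the first polynomial-time algorithms for every fixed $k$ that place no restriction on the parameters of the model.
\end{abstract}

\section{Introduction}

A {\em Hidden Markov Model} (HMM) with $k$ states and $m$ letters consists of an initial distribution $\pi$ on the states, a $k\times k$ {\em transition matrix} $Q$, and an $m\times k$ {\em emission matrix} $E$. The columns of $Q$ and $E$ are probability distributions, and they do not change with time. A Markov chain starts from $\pi$ and moves according to $Q$. At each step we see only a letter, drawn from the column of $E$ for the current state. We write $P^T$ for the distribution of the first $T$ letters. Given independent samples from $P^T$, we want a $k$-state HMM $P'$ with $\TV(P^T,P'^T)\le\epsilon$. We ask for the distribution and not for the parameters, because different parameters can generate the same strings.

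HMMs are a basic model of sequential data, and in practice they are fitted by local search \cite{Rab}. In many uses the alphabet is much larger than the state space. In part-of-speech tagging, for example, the states are a few grammatical categories and the letters are all the words of a language. Almost all of the parameters then sit in the emission matrix.

Abe and Warmuth \cite{AW} studied this regime for {\em probabilistic automata}, a slightly larger class in which the letter may depend on both the current and the next state. For fixed $k$ they gave an algorithm that is polynomial in $T$ and $1/\epsilon$ but exponential in $m$. They proved that a polynomial dependence on $m$ is impossible, even for two states, unless $RP=NP$. However, their lower bound concerns the best fit to an {\em arbitrary} source. It does not apply to data generated by the model.

\begin{question}\label{qs:1}
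For fixed $k$, can every $k$-state HMM be learned in time polynomial in $m$, $T$ and $1/\epsilon$?
\end{question}

There is reason to doubt it. Kearns et al.\ \cite{KMRRSS} and Mossel and Roch \cite{MR} showed that if the matrices may vary with time, then a constant number of states can encode noisy parity. The positive results for HMMs have therefore added assumptions. The spectral algorithms of \cite{MR,HKZ,AHK} need matrices of full rank, and their sample complexity grows with the inverse of a smallest singular value. Other algorithms need generic or well-conditioned parameters \cite{HGKD,SKLV17}, or the ability to sample conditionally on a chosen prefix \cite{KKMZ,LM}. Sharan et al.\ \cite{SKLV18} need no assumption, and achieve average prediction error $\epsilon$ per letter from $m^{O(\log k/\epsilon)}$ samples. To control the whole string one must take this error below $1/T$, and the bound becomes exponential in $T$. The special case in which the state never changes is a mixture model, and it was solved by Li, Rabani, Schulman and Swamy \cite{LRSS}.

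Less is known about {\em probabilistic context-free grammars}, where the hidden object is a tree and we do not even see its shape. Here too the usual method is local search \cite{LY}. The known guarantees assume that the shapes of the parse trees are given \cite{CSCFU}, restrict the form of the grammar \cite{HKL}, or require an anchor word for each nonterminal \cite{CF}.

\begin{question}\label{qs:2}
Can every grammar with a fixed number of nonterminals be learned in polynomial time from its sentences?
\end{question}

\subsection{Our Results}

We answer both questions affirmatively. Throughout, $0<\epsilon\le 1/2$, and our algorithms succeed with probability at least $9/10$.

\begin{theorem}\label{thm:hmm}
There is an algorithm that, given samples from $P^T$ for any $k$-state HMM on $m$ letters, outputs a $k$-state HMM $P'$ with $\TV(P^T,P'^T)\le\epsilon$. It uses $(mkT/\epsilon)^{O(k)}$ samples and runs in time $m^{O(k)}(kT/\epsilon)^{O(k^3)}$. The same holds for probabilistic automata, with $k^5$ in place of $k^3$.
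\end{theorem}

The guarantee also holds in relative entropy, the measure used in \cite{AW} (Corollary~\ref{cor:kl}). So the intractability found there comes entirely from allowing an arbitrary source.

The algorithm reads only the first $2k-1$ letters of each sample. It is classical that two $k$-state models which agree exactly on these letters agree forever \cite{Gil,Paz}. We need a version that tolerates error. The next theorem gives one whose constants depend neither on the alphabet nor on any singular value.

\begin{theorem}\label{thm:short}
For any two $k$-state HMMs or probabilistic automata, and every $T\ge1$,
$$\TV(P^T,P'^T)\;\le\;34\,kT\cdot\TV(P^{2k-1},P'^{\,2k-1})^{1/(2k)}.$$
\end{theorem}

It remains to find {\em some} model that fits the short strings. This is a nonconvex problem in about $mk$ unknowns, so we cannot search for them directly. For nonnegative matrix factorization, Arora, Ge, Kannan and Moitra \cite{AGKM} showed how to recover a large factor from the data and a few unknown linear maps, and, in the approximate case, how to enumerate these and restore nonnegativity by convex programming. We use this technique. The new difficulty is that the same matrix $E$ acts at every position of the string, so we cannot fix one factor and solve for another. We guess $O(k^2)$ numbers. Half of them describe what $E$ does on the directions visible in the data, and half describe the directions that $E$ nearly annihilates. We prove that {\em every} emission matrix consistent with a correct guess fits the data, and one such matrix can be found by linear programming.

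Our methods also apply when the learner can act. Earlier algorithms for partially observable Markov decision processes (POMDPs) assume that the observations reveal enough about the state \cite{JKKL,GMR}. For fixed $k$ and time-independent dynamics this is unnecessary.

\begin{theorem}\label{thm:pomdp}
Given access to a POMDP with $k$ states, $r$ actions and $m$ observations, one can compute in time $m^{O(k)}(rkT/\epsilon)^{O(k^5)}$ a $k$-state POMDP such that, under every policy, the two distributions on histories of length $T$ are within $\epsilon$ in total variation.
\end{theorem}

The exponent of $m$ has to grow linearly with $k$. We show this by a variant of the reductions in \cite{SKLV18,HJW}, under a standard hypothesis stated in Section~\ref{sec:hard}.

\begin{theorem}\label{thm:hard}
Assume Hypothesis~\ref{hyp:xor}. There is a constant $c>0$ such that, for every large enough fixed $k$, no polynomial-time algorithm learns $k$-state HMMs from $m^{ck}$ samples with $\epsilon=1/10$ and $T\le k$. This holds even if it may output any distribution whose probabilities can be evaluated in polynomial time.
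\end{theorem}

Finally we answer Question~\ref{qs:2}. Our grammars are in Chomsky normal form and may be ambiguous.

\begin{theorem}\label{thm:pcfg}
For every $k$ there are a constant $C$ and an algorithm with the following guarantee. Given sentences drawn from a probabilistic context-free grammar with $k$ nonterminals, $m$ terminals and expected sentence length at most $T$, it runs in time $(mT/\epsilon)^{C}$ and outputs a grammar with $k$ nonterminals whose distribution is within $\epsilon$ in total variation.
\end{theorem}

This is a case of a more general statement about latent models with polynomial probabilities (Theorem~\ref{thm:source}). In place of Theorem~\ref{thm:short} it uses Hilbert's basis theorem and real algebraic geometry, as Belkin and Sinha \cite{BS} did for families with a fixed number of parameters. Our families have unboundedly many parameters, and the main point is to make the constants independent of $m$. Unlike Theorem~\ref{thm:hmm}, this argument gives no explicit bound on the exponent.

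Section~\ref{sec:emit} shows how to recover the emission matrix, and all of our algorithms use it. Section~\ref{sec:hmm} treats HMMs and POMDPs, Section~\ref{sec:hard} proves the lower bound, and Section~\ref{sec:gram} treats grammars.

For a vector, $\norm{\cdot}$ denotes the $\ell_1$ norm. For a matrix it denotes the largest $\ell_1$ norm of a column, so that $\norm{Fx}\le\norm F\norm x$ and $\norm{F\otimes G}=\norm F\norm G$. A matrix is {\em stochastic} if its columns are probability distributions. We regard a function on strings of length $\ell$ as a vector. If a hidden string has distribution $\mu$ and each of its letters is passed independently through $E$, the observed string has distribution $E^{\otimes\ell}\mu$.

\section{Recovering the Emission Matrix}\label{sec:emit}

In this section the hidden strings, over an alphabet of size $h$, have an arbitrary distribution. The data need not determine $E$, even approximately. We show that we can still compute a short list containing a matrix that does the same job.

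\begin{theorem}\label{thm:list}
Let $1/\eta\ge2$ be an integer and put $\tau=\eta^2/(2m^L)$. Let $E$ be an unknown $m\times h$ stochastic matrix. For $1\le\ell\le L$, let $\mu^\ell$ be an unknown nonnegative function on $[h]^\ell$ with $\norm{\mu^\ell}\le1$. Suppose we are given nonnegative rational tables $\hat P^\ell$ with $\norm{\hat P^\ell-E^{\otimes\ell}\mu^\ell}\le\tau$.

Then we can compute a list of $K=(h/\eta)^{O(h^2)}$ stochastic matrices, in time $K$ times a polynomial in the size of the input, such that some $E'$ in the list satisfies
$$\norm{E'^{\otimes\ell}\mu^\ell-E^{\otimes\ell}\mu^\ell}\le20\,(3h)^L\eta\qquad\text{for all }\ell\le L.$$
If the input also includes linear inequalities that $E$ satisfies, we can require every matrix in the list to satisfy them.
\end{theorem}

The tables are easy to obtain. With $n$ samples, the empirical frequencies have expected $\ell_1$ error at most $\sqrt{m^\ell/n}$, by Cauchy--Schwarz. So by Markov's inequality,
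\begin{equation}\label{eq:samples}
n=100L^2m^L/\tau^2
\end{equation}
samples give all $L$ tables with probability at least $9/10$.

We will use the following standard fact several times. Such a basis is called a {\em barycentric spanner} in \cite{AK}.

\begin{claim}\label{claim:span}
If a compact set spans a subspace of dimension $g$, then it contains $g$ vectors such that each of its elements is a combination of them with coefficients in $[-1,1]$.
\end{claim}

\begin{proof}
Choose $g$ vectors of the set that span a parallelepiped of maximum volume, and apply Cramer's rule.
\end{proof}

\subsection{Contexts}

\begin{definition}
A {\em context} of type $(\ell,t)$ is a string $c$ of length $\ell\le L$ with a blank in position $t$ and letters of $[m]$ in the other positions. Its {\em hidden vector} $x_c\in\R^h$ is given by
$$x_c(i)=\sum_{s\in[h]^\ell:\;s_t=i}\mu^\ell(s)\prod_{t'\ne t}E_{c_{t'},s_{t'}}.$$
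\end{definition}

The $\sigma$th entry of $Ex_c$ is the probability of the string obtained by writing $\sigma$ in the blank. So the tables contain a vector $\hat z_c\in\R^m$ with $\norm{\hat z_c-Ex_c}\le\tau$. Since $x_c$ is nonnegative, $\norm{Ex_c}=\norm{x_c}$. For each type, these norms sum to $\norm{\mu^\ell}\le1$.

Call $c$ {\em heavy} if $\norm{\hat z_c}\ge\eta/m^L$, and {\em light} otherwise. A light context has $\norm{x_c}\le2\eta/m^L$. Hence, for each type,
\begin{equation}\label{eq:light}
\sum_{c\text{ light}}\norm{x_c}\le2\eta.
\end{equation}
For a heavy context $x_c\neq0$, and we put $y_c=x_c/\norm{x_c}$ and $a_c=\hat z_c/\norm{\hat z_c}$. The algorithm knows $a_c$ but not $y_c$. They are related by
\begin{equation}\label{eq:heavy}
\norm{a_c-Ey_c}\le2\tau/\norm{\hat z_c}\le\eta.
\end{equation}

Greedily choose a maximal set $\calN$ of heavy contexts such that $\norm{a_c-a_{c'}}>3\eta$ for distinct $c,c'\in\calN$.

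\begin{claim}\label{claim:net}
We have $|\calN|\le(3/\eta)^h$. For every heavy $c$ there is a $c'\in\calN$ with $\norm{E(y_c-y_{c'})}\le5\eta$.
\end{claim}

\begin{proof}
By \eqref{eq:heavy}, distinct $c,c'\in\calN$ satisfy $\norm{y_c-y_{c'}}\ge\norm{E(y_c-y_{c'})}>\eta$. These vectors lie in the unit ball of $\R^h$, so by comparing volumes there are at most $(1+2/\eta)^h$ of them. The second statement follows from maximality and \eqref{eq:heavy}.
\end{proof}

\subsection{The Linear Program}

The algorithm enumerates all choices of
\begin{itemize}
\item a number $g\le h$ and contexts $c_1,\dots,c_g\in\calN$,
\item vectors $\tilde y_1,\dots,\tilde y_g\in[0,1]^h$ whose entries are multiples of $\eta/h$, and
\item vectors $\tilde u_1,\dots,\tilde u_h\in[-1/\eta,1/\eta]^h$ whose entries are multiples of $1/h$.
\end{itemize}
There are $(h/\eta)^{O(h^2)}$ choices. For each one it looks for a stochastic matrix $E'$ that satisfies the additional input inequalities, if there are any, and
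\begin{equation}\label{eq:lp}
\norm{E'\tilde y_i-a_{c_i}}\le2\eta\quad(i\le g),\qquad\qquad\norm{E'\tilde u_i}\le2\quad(i\le h).
\end{equation}
This is a linear program of polynomial size. Whenever it is feasible, one solution is added to the list.

We now describe the choice that works. Apply Claim~\ref{claim:span} to $\{y_c:c\in\calN\}$, and let $y_{c_1},\dots,y_{c_g}$ be the vectors it provides. Apply it also to the unit ball of the norm $x\mapsto\norm{Ex}+\eta\norm x$. This gives $u_1,\dots,u_h$ with $\norm{Eu_i}\le1$ and $\norm{u_i}\le1/\eta$, such that every $x\in\R^h$ can be written as
\begin{equation}\label{eq:basis}
x=\sum_i\alpha_iu_i\quad\text{with}\quad|\alpha_i|\le\norm{Ex}+\eta\norm x.
\end{equation}
Round entries toward zero to get grid vectors with $\norm{\tilde y_i-y_{c_i}}\le\eta$ and $\norm{\tilde u_i-u_i}\le1$. By \eqref{eq:heavy}, $E$ itself satisfies \eqref{eq:lp} for this choice. So the program is feasible. Let $E'$ be any solution, and put $D=E'-E$.

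\subsection{Every Solution Fits}

The second group of constraints forces $E'$ to nearly annihilate whatever $E$ does. The first group forces the two matrices to agree on the hidden vectors.

\begin{lemma}\label{lem:dom}
For every $x\in\R^h$, $\norm{E'x}\le3h\,(\norm{Ex}+\eta\norm x)$.
\end{lemma}

\begin{proof}
We have $\norm{E'u_i}\le\norm{E'\tilde u_i}+\norm{u_i-\tilde u_i}\le3$. Now use \eqref{eq:basis}.
\end{proof}

\begin{lemma}\label{lem:one}
For all $t\le\ell\le L$, $\norm{(E^{\otimes(t-1)}\otimes D\otimes E^{\otimes(\ell-t)})\mu^\ell}\le34h\eta$.
\end{lemma}

\begin{proof}
The left side equals $\sum_c\norm{Dx_c}$, summed over the contexts of type $(\ell,t)$. By \eqref{eq:heavy} and \eqref{eq:lp},
$$\norm{Dy_{c_i}}\le\norm{E'(y_{c_i}-\tilde y_i)}+\norm{E'\tilde y_i-a_{c_i}}+\norm{a_{c_i}-Ey_{c_i}}\le4\eta.$$
By the choice of the $c_i$, it follows that $\norm{Dy_{c'}}\le4h\eta$ for all $c'\in\calN$.

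Let $c$ be heavy, take $c'$ from Claim~\ref{claim:net}, and put $e=y_c-y_{c'}$. Then $\norm{Ee}\le5\eta$ and $\norm e\le2$. Lemma~\ref{lem:dom} gives $\norm{De}\le21h\eta+5\eta\le26h\eta$, and so $\norm{Dy_c}\le30h\eta$. Thus the heavy contexts contribute at most $30h\eta$ to the sum. Since $\norm D\le2$, the light contexts contribute at most $4\eta$ by \eqref{eq:light}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:list}]
We have the telescoping identity
$$E'^{\otimes\ell}-E^{\otimes\ell}=\sum_{t=1}^\ell E'^{\otimes(t-1)}\otimes D\otimes E^{\otimes(\ell-t)}.$$
Fix $t$, and for $0\le j\le t-1$ put
$$R_j=\norm{(E'^{\otimes j}\otimes E^{\otimes(t-1-j)}\otimes D\otimes E^{\otimes(\ell-t)})\mu^\ell}.$$
Lemma~\ref{lem:one} says that $R_0\le34h\eta$. For $j<t-1$, the expressions for $R_j$ and $R_{j+1}$ differ only in position $j+1$. Let $Y$ be the vector obtained by using the identity matrix in that position, so that $\norm Y\le2$. Each way of fixing the other positions of $Y$ leaves a vector in $\R^h$. Applying Lemma~\ref{lem:dom} to these vectors and summing gives $R_{j+1}\le3h(R_j+2\eta)$.

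Hence $R_{j+1}+3\eta\le3h(R_j+3\eta)$, and so $R_{t-1}\le37h\,(3h)^{t-1}\eta$. The sum of these bounds over $t\le L$ is at most $\frac{37}{3}\cdot\frac32\,(3h)^L\eta\le20\,(3h)^L\eta$.
\end{proof}

\section{Hidden Markov Models}\label{sec:hmm}

It is convenient to treat HMMs, automata and POMDPs together.

\begin{definition}
A {\em POMDP} with $k$ states consists of an initial distribution $\pi$ and nonnegative $k\times k$ matrices $A_{a,\sigma}$, for $a\in[r]$ and $\sigma\in[m]$, such that $\sum_\sigma A_{a,\sigma}$ is stochastic for each $a$. The entry $A_{a,\sigma}(j,i)$ is the probability that action $a$ in state $i$ produces the observation $\sigma$ and leads to state $j$. A {\em probabilistic automaton} is the case $r=1$.
\end{definition}

An HMM is the automaton with $A_\sigma=Q\cdot\mathrm{diag}(E_{\sigma,1},\dots,E_{\sigma,k})$. A {\em policy} chooses each action as a function of the earlier observations. Under a policy, the observations $\sigma_1,\dots,\sigma_t$ have probability $\one^\top A_{a_t,\sigma_t}\cdots A_{a_1,\sigma_1}\pi$, where the $a_i$ are the actions it chooses. Randomized policies are mixtures of these, so our bounds will cover them as well.

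\subsection{Structure Theorem: Short Strings Suffice}

Take a POMDP with $N$ states, and define seminorms on $\R^N$ by
$$p_0(x)=|\one^\top x|,\qquad p_{t+1}(x)=\max_a\sum_\sigma p_t(A_{a,\sigma}x).$$
Unrolling the recursion, $p_t(x)$ is the maximum over policies of $\sum_{\sigma_1,\dots,\sigma_t}|\one^\top A_{a_t,\sigma_t}\cdots A_{a_1,\sigma_1}x|$. Since $\sum_\sigma A_{a,\sigma}$ is stochastic, we have $p_0\le p_1$ and
\begin{equation}\label{eq:contract}
\sum_\sigma\norm{A_{a,\sigma}x}\le\norm x.
\end{equation}
By induction, $p_t(x)\le p_{t+1}(x)\le\norm x$ for all $t$.

\begin{lemma}[Structure Lemma]\label{lem:struct}
If $\norm x\le1$ and $T\ge1$, then $p_T(x)\le17NT\cdot p_{N-1}(x)^{1/N}$.
\end{lemma}

The classical proof of the exact statement observes that the kernels of the $p_t$ stop shrinking after $N$ steps, and that the final kernel is invariant. We look instead for a subspace that is {\em almost} in the kernel and {\em almost} invariant. The error in leaving it could compound at every step, but \eqref{eq:contract} will show that it only adds up.

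For a seminorm $p$ on $\R^N$, let $s_j(p)$ be the largest $s$ such that $p(v)\ge s\norm v$ for all $v$ in some subspace of dimension $j$.

\begin{claim}\label{claim:john}
For $j<N$, there is a subspace of dimension $N-j$ on which $p(w)\le Ns_{j+1}(p)\norm w$.
\end{claim}

\begin{proof}
By John's theorem \cite{John}, applied modulo the kernel of $p$, there is a matrix $M$ with $\norm{Mx}_2\le p(x)\le\sqrt N\norm{Mx}_2$ for all $x$. Let $\lambda$ be its $(j+1)$st largest singular value. On the span of the top $j+1$ right singular vectors, $p(v)\ge\lambda\norm v_2\ge\lambda\norm v/\sqrt N$. So $\lambda\le\sqrt Ns_{j+1}(p)$. On the span of the bottom $N-j$, we have $p(w)\le\sqrt N\lambda\norm w_2\le Ns_{j+1}(p)\norm w$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:struct}]
Fix $0<\gamma\le1/(2N)$. Put $b_j=s_j(p_{j-1})$ for $1\le j\le N$, and $b_{N+1}=0$. Note that $b_1=1$. Let $j$ be the first index with $b_{j+1}\le\gamma b_j$, and write $b=b_j$. Then $\gamma^{N-1}\le b\le1$.

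By the definition of $b$ and Claim~\ref{claim:john}, there are subspaces $V$ and $W$ of dimensions $j$ and $N-j$ such that
$$p_{j-1}(v)\ge b\norm v\quad(v\in V),\qquad\qquad p_j(w)\le N\gamma b\norm w\quad(w\in W).$$
If $j=N$ we take $W=\{0\}$. Since $p_{j-1}\le p_j$ and $N\gamma\le1/2$, the two subspaces meet only in $0$. So every $y\in\R^N$ splits as $y=v+w$ with $v\in V$ and $w\in W$. We have
$$b\norm v\le p_{j-1}(y)+p_{j-1}(w)\le p_{j-1}(y)+N\gamma b(\norm y+\norm v),$$
and therefore
\begin{equation}\label{eq:split}
\norm v\le2p_{j-1}(y)/b+2N\gamma\norm y.
\end{equation}

Let $c_t$ be the maximum of $p_t(w)$ over $w\in W$ with $\norm w\le1$. Then $c_0\le N\gamma$, and $c_t\le1$ for all $t$. Take such a $w$ and an action $a$, and split $A_{a,\sigma}w=v_\sigma+w_\sigma$. Summing \eqref{eq:split} over $\sigma$ and using \eqref{eq:contract},
$$\sum_\sigma\norm{v_\sigma}\le2p_j(w)/b+2N\gamma\le4N\gamma,\qquad\text{and so}\qquad\sum_\sigma\norm{w_\sigma}\le1+4N\gamma.$$
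It follows that
$$\sum_\sigma p_t(A_{a,\sigma}w)\le4N\gamma+c_t(1+4N\gamma)\le c_t+8N\gamma.$$
Thus $c_{t+1}\le c_t+8N\gamma$, and $c_T\le(1+8T)N\gamma$.

Now split $x=v+w$, and put $\delta=p_{N-1}(x)\ge p_{j-1}(x)$. By \eqref{eq:split},
$$p_T(x)\le\norm v+c_T(1+\norm v)\le2\norm v+c_T\le4\delta\gamma^{1-N}+(5+8T)N\gamma.$$
If $0<\delta^{1/N}\le1/(2N)$, we take $\gamma=\delta^{1/N}$ and obtain the lemma. If $\delta=0$, we let $\gamma$ tend to $0$. In the remaining case the claimed bound exceeds $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:short}]
Place the two models side by side, as one automaton with $N=2k$ states and block-diagonal matrices. For $x=\frac12(\pi,-\pi')$ we have $\norm x=1$ and $p_t(x)=\TV(P^t,P'^t)$. Now apply Lemma~\ref{lem:struct}.
\end{proof}

For $k\ge2$, the exponent $1/(2k)$ cannot be raised above $1/(k-1)$. To see this, consider a chain that starts in state $1$, advances from $i$ to $i+1$ with probability $1/n$, and otherwise stays put. State $k$ is absorbing. Let two HMMs emit the same letter in all states but the last, and different letters there. Their distance is at most $(4/n)^{k-1}$ at length $2k-1$, and at least $1/2$ at length $2kn$.

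\subsection{Algorithm for Hidden Markov Models}

\begin{proof}[Proof of Theorem~\ref{thm:hmm}]
Write $\theta=(\pi,Q)$. For an HMM the hidden letters are the states, and $h=k$. For an automaton, put $Q=\sum_\sigma A_\sigma$ and let the hidden letters be the transitions $(i,j)$. Then $h=k^2$, and we write $A_\sigma(j,i)=Q_{ji}E_{\sigma,(i,j)}$ with $E$ stochastic. In both cases $P^\ell=E^{\otimes\ell}\mu_\theta^\ell$, where $\mu_\theta^\ell$ is the distribution of the first $\ell$ hidden letters. Set
$$L=\min(T,2k-1),\qquad\delta=\Big(\frac{\epsilon}{34kT}\Big)^{2k},\qquad1/\eta=\big\lceil11(3h)^L/\delta\big\rceil.$$

The algorithm has three steps.
\begin{enumerate}
\item Draw the number of samples given in \eqref{eq:samples}. Form the tables $\hat P^\ell$ from their prefixes, and compute the list of Theorem~\ref{thm:list}.
\item Enumerate the grid of all $\theta'=(\pi',Q')$ whose entries are multiples of $\eta/(2k)$.
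\item Output the pair $(\theta',E')$, with $E'$ in the list, that minimizes $\norm{E'^{\otimes L}\mu^L_{\theta'}-\hat P^L}$.
\end{enumerate}

Suppose that the tables are accurate. For some grid point, $\pi'$ and each column of $Q'$ are within $\eta$ of the true ones. Coupling the two chains step by step gives $\norm{\mu^L_{\theta'}-\mu^L_\theta}\le(L+1)\eta$. Pair this point with the matrix promised by Theorem~\ref{thm:list}. The resulting model is within $20(3h)^L\eta+(L+1)\eta+\tau$ of $\hat P^L$, and hence so is the output. Therefore
\begin{equation}\label{eq:fit}
\norm{P'^L-P^L}\le20(3h)^L\eta+(L+1)\eta+2\tau\le21(3h)^L\eta\le2\delta.
\end{equation}
If $L=T$ we are done. Otherwise Theorem~\ref{thm:short} gives $\TV(P^T,P'^T)\le34kT\delta^{1/(2k)}=\epsilon$.

Since $1/\eta=(kT/\epsilon)^{O(k)}$, the number of samples is $(mkT/\epsilon)^{O(k)}$. There are $(kT/\epsilon)^{O(kh^2)}$ pairs, and each is computed and evaluated in time $(mkT/\epsilon)^{O(k)}$.
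\end{proof}

\begin{corollary}\label{cor:kl}
For fixed $k$, we can also achieve $\mathrm{KL}(P^T\,\Vert\,P'^T)\le\epsilon$ in time $\poly(m,T,1/\epsilon)$.
\end{corollary}

\begin{proof}
Run the algorithm with accuracy $\epsilon'$. Then mix each column of $E'$ with the uniform distribution, giving the latter weight $\epsilon'$. The distance is now at most $(T+1)\epsilon'$, and every string has probability at least $1/R$, where $R=(m/\epsilon')^T$. For $1\le u\le R$ we have $u\ln u\le(u-1)(1+\ln R)$. So the relative entropy is at most $(T+1)\epsilon'(1+\ln R)$, and it suffices to take $1/\epsilon'=\poly(m,T,1/\epsilon)$.
\end{proof}

\subsection{Adding Actions}

For a POMDP we explore with random actions. The only new issue is that the output must be normalized separately for each action.

\begin{proof}[Proof of Theorem~\ref{thm:pomdp}]
Keep $L$, $\delta$ and $h=k^2$ as above, and set $1/\eta=\lceil r^L(21(3h)^L+Lr)/\delta\rceil$. Run episodes of length $L$ with uniformly random actions. The pairs $(a,\sigma)$ are then generated by the automaton with matrices $A_{a,\sigma}/r$, over an alphabet of size $rm$. Let $\pi$, $Q$ and $E$ be its parameters.

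Run the algorithm for automata with one change. For each grid point $(\pi',Q')$, compute a separate list, subject to the linear inequalities
$$|n_{a,i}-1/r|\le\eta\quad\text{for all }a,i,\qquad\text{where}\quad n_{a,i}=\sum_{\sigma,j}Q'_{ji}E'_{(a,\sigma),(i,j)}.$$
When the columns of $Q'$ are within $\eta$ of those of $Q$, the true $E$ satisfies these inequalities. So the selected automaton is within $21(3h)^L\eta$ of the truth at length $L$, as in \eqref{eq:fit}.

Since $\eta<1/r$, each $n_{a,i}$ is positive. Output the POMDP with initial distribution $\pi'$ and
$$A'_{a,\sigma}(j,i)=Q'_{ji}E'_{(a,\sigma),(i,j)}/n_{a,i}.$$
Under random actions, one step of this POMDP from state $i$ differs from one step of the selected automaton by $\sum_a|n_{a,i}-1/r|\le r\eta$ in $\ell_1$. So under random actions its distance from the truth at length $L$ is at most $(21(3h)^L+Lr)\eta\le\delta/r^L$.

Every action sequence of length $L$ is played with probability $r^{-L}$. Hence the distance at length $L$ under any policy is at most $\delta$. If $L<T$, place the two POMDPs side by side and apply Lemma~\ref{lem:struct} to $x=\frac12(\pi,-\pi')$. The running time follows from $1/\eta=(rkT/\epsilon)^{O(k)}$.
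\end{proof}

\section{Intractability for Many States}\label{sec:hard}

In this section we show that the dependence on $m$ in Theorem~\ref{thm:hmm} has the right form. A {\em planted} $\ell$-XOR equation for a secret $s\in\{0,1\}^n$ is a uniformly random $\ell$-subset of $[n]$ together with a label. The label is the parity of $s$ on that subset, flipped with probability $1/10$. In a {\em null} equation the label is a fair coin.

\begin{hypothesis}[Noisy XOR]\label{hyp:xor}
There is a $\gamma>0$ such that, for every large enough fixed $\ell$, no randomized polynomial-time algorithm distinguishes $n^{\gamma\ell}$ planted equations, for a uniformly random secret, from $n^{\gamma\ell}$ null equations with advantage $1/2$.
\end{hypothesis}

Assumptions of this kind go back to Alekhnovich \cite{Ale}. This one is believed to hold for every $\gamma<1/2$, in line with the lower bounds for statistical algorithms in \cite{FPV}.

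\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Take $c=\gamma/5$ and $\ell=\lfloor(k-2)/4\rfloor$, so that $\ell>k/5$ for large $k$. Split $[n]$ into nearly equal blocks $B_1,\dots,B_\ell$, and keep only the equations with one variable in each block. The fraction kept is bounded below in terms of $\ell$ alone, with high probability. Write each kept equation as a string of length $T=\ell+1$ over $m=n+2$ letters: its variables in order, then its label.

Planted strings are generated by an HMM with $4\ell+2\le k$ states. For $t\le\ell$, the state $(t,p,b)$ records the secret bit $b$ of the $t$th variable and the parity $p$ of the first $t$ secret bits. It emits a uniform element of $\{i\in B_t:s_i=b\}$. For $t<\ell$ it moves to $(t+1,p\oplus b',b')$, with probability equal to the fraction of $i\in B_{t+1}$ with $s_i=b'$. The initial state is chosen in the same way. From $(\ell,p,b)$ the chain moves to one of two absorbing states, which emits the label $p$ with probability $9/10$ and the other label otherwise.

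Since $m^{ck}=o(n^{\gamma\ell})$, we have enough strings to run the learner. We stop it, and any evaluation of its output, at the promised time bound. On $1000$ further strings, predict the label that the output $P'$ makes more likely given the variables.

In the planted case, suppose that the learner succeeds. The true parity has error at most $1/10+\epsilon$ under $P'$. Our predictor is optimal for $P'$, so its error under the true distribution is at most $1/10+2\epsilon=3/10$. In the null case its error is exactly $1/2$. Comparing the observed error rate with $2/5$ distinguishes the two cases with advantage greater than $1/2$.
\end{proof}

\section{Grammars and Other Polynomial Sources}\label{sec:gram}

Theorem~\ref{thm:list} made no use of the Markov property. So to go beyond HMMs, we only need a replacement for Theorem~\ref{thm:short}.

\begin{definition}[Polynomial source]
Let $\Theta$ be a product of finitely many probability simplices. A {\em polynomial source} assigns to each $\theta\in\Theta$ a nonnegative function $\mu_\theta$ on the nonempty strings over $[h]$, of total mass at most $1$, such that
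\begin{enumerate}
\item for each string $w$, $\mu_\theta(w)$ is a polynomial in $\theta$ with rational coefficients, and
\item for some constant $a$, and all $T,\theta,\theta'$, we have $\sum_{|w|\le T}|\mu_\theta(w)-\mu_{\theta'}(w)|\le(2T)^a\norm{\theta-\theta'}$.
\end{enumerate}
Given an $m\times h$ stochastic matrix $E$, we write $P_{\theta,E}$ for the function on strings over $[m]$ whose restriction to length $\ell$ is $E^{\otimes\ell}\mu_\theta^\ell$. Here $\mu_\theta^\ell$ is the restriction of $\mu_\theta$ to length $\ell$.
\end{definition}

\begin{theorem}\label{thm:source}
For every polynomial source there are a constant $C$ and an algorithm with the following guarantee. Suppose that $P_{\theta,E}$ is a probability distribution with expected length at most $T$. Given samples from it, the algorithm runs in time $(mT/\epsilon)^C$ and outputs $\theta'$ and $E'$ with $\sum_w|P_{\theta,E}(w)-P_{\theta',E'}(w)|\le\epsilon$.
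\end{theorem}

\subsection{General Structure Theorem: Short Strings Suffice}

We use the \L ojasiewicz inequality in the following form \cite[Corollary 2.6.7]{BCR}. Let $f$ and $g$ be continuous semi-algebraic functions on a compact semi-algebraic set, and suppose that $g$ vanishes wherever $f$ does. Then $|g|\le C_0|f|^c$ for some constants $C_0,c>0$.

For two models $(\theta,E)$ and $(\theta',E')$, put $\Delta_T=\sum_{|w|\le T}|P_{\theta,E}(w)-P_{\theta',E'}(w)|$.

\begin{lemma}\label{lem:gen}
For every polynomial source there are constants $L$, $C_1$ and $c>0$ such that, for every alphabet size $m$, every two models and every $T\ge1$,
$$\Delta_T\le(2T)^{C_1}\Delta_L^{\,c}.$$
\end{lemma}

A direct application of the inequality to all the parameters would give constants that depend on $m$. So we first compress the two emission matrices into one matrix of constant size. This matrix may have negative entries, and we return to the original alphabet before we bound the error on long strings.

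\begin{proof}
Put $H=2h$, and let $F=[E\;\;E']$, an $m\times H$ stochastic matrix. Define $\nu=\nu_{\theta,\theta'}$ on nonempty strings over $[H]$ as follows. It equals $\mu_\theta$ on strings over the first $h$ letters, $-\mu_{\theta'}$ on strings over the last $h$ letters, and zero on all others. Then $\Delta_T=\sum_{\ell\le T}\norm{F^{\otimes\ell}\nu^\ell}$.

\begin{claim}
There are matrices $Z\in\R^{m\times H}$ and $S\in\R^{H\times m}$ with $\norm Z\le1$ and $\norm S\le H$, such that $G=SF$ has entries in $[-1,1]$ and $F=ZG$.
\end{claim}

\begin{proof}
Apply Claim~\ref{claim:span} to the unit $\ell_1$ ball of the column span of $F$, and let the resulting basis be the columns of $Z$. Each coordinate functional of this basis has norm at most $1$. By the Hahn--Banach theorem it extends to a functional on $\R^m$ with coefficients in $[-1,1]$. Let these be the rows of $S$. If the span has dimension less than $H$, pad both matrices with zeros.
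\end{proof}

For each nonempty string $w$ over $[H]$, consider
$$f_w(G,\theta,\theta')=\big(G^{\otimes|w|}\nu_{\theta,\theta'}^{|w|}\big)(w)$$
as a polynomial in $\theta$, $\theta'$ and the $H^2$ entries of $G$. These polynomials do not depend on $m$. By Hilbert's basis theorem there is an $L$ such that the $f_w$ with $|w|\le L$ generate an ideal containing every $f_w$.

Let $X=[-1,1]^{H\times H}\times\Theta\times\Theta$ and $f=\sum_{|w|\le L}|f_w|$. Let $X_0$ be the zero set of $f$ in $X$. It is nonempty, since it contains the points with $G=0$. Apply the \L ojasiewicz inequality on $X$ to $f$ and the $\ell_1$ distance to $X_0$. The constants $C_0$ and $c$ depend only on the source.

At our point $(G,\theta,\theta')$ we have $G^{\otimes\ell}\nu^\ell=S^{\otimes\ell}F^{\otimes\ell}\nu^\ell$, so $f\le H^L\Delta_L$. Hence there is a point $(\bar G,\bar\theta,\bar\theta')\in X_0$ at distance
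$$\rho\le C_0(H^L\Delta_L)^c.$$
Put $\bar\nu=\nu_{\bar\theta,\bar\theta'}$ and $\bar F=Z\bar G$. All the $f_w$ vanish on $X_0$, so for {\em every} $\ell$,
$$\bar F^{\otimes\ell}\bar\nu^\ell=Z^{\otimes\ell}\bar G^{\otimes\ell}\bar\nu^\ell=0.$$
Also $\norm F=1$ and $\norm{\bar F-F}\le\rho$. Expanding the tensor power gives $\norm{F^{\otimes\ell}-\bar F^{\otimes\ell}}\le(1+\rho)^\ell-1$. Therefore
$$\norm{F^{\otimes\ell}\nu^\ell}\le\norm{\nu^\ell-\bar\nu^\ell}+\big((1+\rho)^\ell-1\big)\norm{\bar\nu^\ell}.$$
Sum this over $\ell\le T$, and recall that $\sum_\ell\norm{\bar\nu^\ell}\le2$. If $T\rho\le1$, then $(1+\rho)^T-1\le2T\rho$, and we get $\Delta_T\le(2T)^a\rho+4T\rho$. If $T\rho>1$, the same bound holds because $\Delta_T\le2$. Substituting the bound on $\rho$ proves the lemma.
\end{proof}

\subsection{Algorithm for Grammars}

\begin{proof}[Proof of Theorem~\ref{thm:source}]
Take $L$, $C_1$ and $c$ from Lemma~\ref{lem:gen}. For $\ell\le L$, let $\hat P^\ell(w)$ be the fraction of samples equal to $w$. Compute the list of Theorem~\ref{thm:list}, and a grid of $(1/\eta)^{O(1)}$ points that comes within $\eta$ of every point of $\Theta$. Output the pair $(\theta',E')$ that minimizes $\sum_{\ell\le L}\norm{E'^{\otimes\ell}\mu_{\theta'}^\ell-\hat P^\ell}$. This requires evaluating only a fixed finite set of polynomials. As in \eqref{eq:fit}, the output and the true model satisfy
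$$\Delta_L\le20L(3h)^L\eta+(2L)^a\eta+2L\tau=O(\eta).$$

Put $T'=\lceil8T/\epsilon\rceil$. By Lemma~\ref{lem:gen}, we can choose $1/\eta=(T/\epsilon)^{O(1)}$ so that $\Delta_{T'}\le\epsilon/4$. By Markov's inequality, the true model gives mass at most $\epsilon/8$ to strings longer than $T'$. The output has total mass at most $1$, so it gives them mass at most $3\epsilon/8$. The total error is less than $\epsilon$. Since $h$ and $L$ are constants, the running time is polynomial in $m$ and $1/\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pcfg}]
A grammar in Chomsky normal form expands a nonterminal $A$ as follows. With probability $\theta_{A,BC}$ it replaces $A$ by two nonterminals $BC$. With the remaining probability $\theta_{A,\bullet}$ it makes $A$ a leaf, which then emits the terminal $\sigma$ with probability $E_{\sigma,A}$. So $\Theta$ is a product of $k$ simplices. Let $h=k$, and let the hidden string list the nonterminals at the leaves from left to right. The distribution of the sentence is $P_{\theta,E}$.

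Each hidden string has finitely many derivation trees, so its probability is a polynomial in $\theta$. The hidden string has length at most $T$ exactly when the leftmost derivation ends within $2T-1$ steps. We can couple the derivations for $\theta$ and $\theta'$ so that they separate at each step with probability at most $\norm{\theta-\theta'}/2$. This gives the second condition, with $a=1$. Hence Theorem~\ref{thm:source} applies.

It remains to ensure that the derivations of the output grammar end with probability one. For this we discard the grid points whose derivation trees have infinite expected size. They can be recognized by linear programming. Indeed, let $M_{AB}$ be the expected number of children $B$ of a node $A$, where $A$ and $B$ range over the nonterminals reachable from the start symbol. The expected size is finite exactly when some $x\ge0$ satisfies $x\ge\one+Mx$.

The analysis needs only one surviving grid point within $\eta$ of $\theta$. Take the grid with spacing $\eta/(2k^3)$, round each $\theta_{A,BC}$ down, and add the remainder to $\theta_{A,\bullet}$. The derivation tree of this grammar can be coupled to be a subtree of the true one, so its expected size is finite.
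\end{proof}

\section*{Concluding Remarks}

With a fixed number of states, degenerate parameters are not an obstacle to efficient learning. The hard instances in the literature all use something more: many states, matrices that vary with time, or data from outside the model.

Two quantitative questions remain. For HMMs the exponent of $m$ is optimal under Hypothesis~\ref{hyp:xor}, but we do not know the right exponent of $T/\epsilon$. Is there a proper learning algorithm that runs in time $(mkT/\epsilon)^{O(k)}$? For grammars our proof gives no computable bound on the exponent. Such a bound on the length $L$ in Lemma~\ref{lem:gen} would decide whether two probabilistic grammars generate the same distribution, and as far as we know that problem is still open \cite{FJKW}.

\end{document}
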